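\documentclass[a4paper,11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\paragraphNew}[1]{\paragraph{\underline{#1}}}
\newcommand{\R}{\mathbb R}
\newcommand{\Th}{\mathcal T_h}
\newcommand{\ND}{\mathcal N_D}
\newcommand{\Ot}{\widetilde O}
\newcommand{\bbf}{\mathbf f}
\newcommand{\bbn}{\mathbf n}
\renewcommand{\div}{\operatorname{div}}

\title{A nearly linear time solver for well-shaped trusses\\ and linear elasticity problems on arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm for the stiffness system of a well-shaped, stiffly connected truss or finite element mesh with $N$ nodes. It reaches relative accuracy $\epsilon$ in the energy norm with $O(N\log^cN\,\log(1/\epsilon))$ arithmetic operations, in every fixed dimension, whatever the shape and the topology of the body. The method describes each element by one rigid body motion and treats unions of elements as virtual elements. We also cover locally refined meshes, and a mixed scheme with arbitrary jumps of the elastic moduli.
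\end{abstract}

\section{Introduction}

Linear systems in graph Laplacians can be solved in nearly linear time, as shown by Spielman and Teng \cite{ST}; see also \cite{KMP,KS}. No structure of the graph is needed. The result carries over to finite elements for scalar diffusion on arbitrary domains \cite{BHV}, and to connection Laplacians with unitary transition matrices \cite{KLPSS}.

Linear elasticity has resisted this theory, because the kernel of an element contains the rotations. Multigrid and domain decomposition methods work well on a fixed body \cite{TW,VMB}, but their analysis depends on the geometry of the body or of its subdomains, for instance through Korn's constant. These bounds degenerate for slender parts, foams and lattices. On the other side, Kyng and Zhang \cite{KZ} proved that systems for unrestricted trusses are as hard as general linear systems. The natural class is therefore that of \emph{well-shaped, stiffly connected} meshes, with no hypothesis on the domain they fill.

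The best bounds we know for this class are the following. Nested dissection \cite{LRT,MT} costs $O(N^{3/2})$ operations in two dimensions and $O(N^2)$ in three. With matrix multiplication exponent $\omega$, the exponents become $\omega/2$ and $2\omega/3$. For plane trusses, Daitch and Spielman \cite{DS}, building on \cite{ShT}, obtained $O(N^{5/4}(\log^2N\log\log N)^{3/4}\log(1/\epsilon))$. For space trusses that are unions of $k$ convex pieces of bounded aspect ratio, Kyng, Peng, Schwieterman and Zhang \cite{KPSZ} obtained $O(k^{1/3}N^{5/3}\log(1/\epsilon))$. To our knowledge, it has remained open, even in the plane, whether nearly linear time is possible. We prove that it is, in every dimension (Theorem~\ref{th:main}).

Our starting point is the Hellinger--Reissner Virtual Element Method of Dassi, Lovadina and Visinoni \cite{DLV}, which follows \cite{AMLP,volley}. There an element carries one rigid body motion, and it interacts with a neighbour only through the force and the moment on their common face. Its interior is defined by a local problem that is never solved exactly, since an equivalent computable form suffices. The first feature turns the body into a graph with $6\times6$ matrix weights. We apply the second one recursively, to the portions of this graph lying in dyadic cubes. If the bending stiffness is increased enough, all the weights in a cube become multiples of a single matrix, and the local problem becomes a scalar Laplacian. Doubling the cubes halves the number of interface unknowns and costs a factor $4$ in the condition number. A quadratic polynomial recovers that factor with two recursive calls. The three rates balance exactly, and the remaining losses can be made summable over the levels.

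Several tools are borrowed. Comparing rigid motions across faces appears in \cite{Brenner,DS,ShT}. Polynomial stabilization of a multilevel cycle is due to Axelsson and Vassilevski \cite{AV}, and local Schur complements were used in such cycles by Kraus \cite{Kraus}. We also use auxiliary spaces \cite{Xu}, randomly shifted grids \cite{Arora}, and Vaidya's maximum spanning trees (see \cite{BGHNT}). What we add is the gradual stiffening, together with the critical balance described above.

Section~\ref{s:pb} states the problem, and Section~\ref{s:method} builds the preconditioner. Its analysis and the main theorem are in Section~\ref{s:theory}. Section~\ref{s:appl} treats three families of discretizations, and some conclusions close the paper.

\paragraph{Matrix notation.}
We identify a symmetric matrix $M$ with the form $M(x)=x^TMx$, and set $\|x\|_M^2=M(x)$. The order of forms is denoted by $\preceq$, and the pseudoinverse by $M^\dagger$. The Laplacian of a graph with weights $c_e>0$ is the form $\sum_{e=\{u,v\}}c_e(x_u-x_v)^2$. We write $a\lesssim b$ if $a\le Cb$, where $C$ depends only on the dimension $d$ and on the shape parameter $\gamma$ introduced below. We write $a\simeq b$ if $a\lesssim b\lesssim a$.

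\paragraph{Cost notation.}
We count operations on real numbers in exact arithmetic. If $N\ge2$ is the size of the input, $\Ot(a)$ denotes a quantity $\lesssim a\log^cN$, with $c$ an absolute constant. \emph{With high probability} means with probability at least $1-N^{-b}$, where $b$ is any constant fixed in advance.

\section{The elasticity problem in algebraic form}\label{s:pb}

Let $d\ge2$, and let $RM$ be the space of maps $r(x)=\alpha+\Omega x$ with $\alpha\in\R^d$ and $\Omega$ skew-symmetric. For $x\in\R^d$ and $\lambda>0$ we set
\[
\|r\|_{x,\lambda}^2:=|r(x)|^2+\lambda^2|\nabla r|^2 ,
\]
with the Frobenius norm on matrices.

\paragraphNew{The stiffness system.}
We are given nodes $p_1,\dots,p_N\in\R^d$, covered by a family $\Th$ of sets of nodes, called elements. A displacement $u=(u_i)$ assigns a vector of $\R^d$ to each node, and vanishes on a possibly empty set $\ND$ of clamped nodes. We put
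\[
|u|_E^2:=\min_{r\in RM}\sum_{i\in E}|u_i-r(p_i)|^2,\qquad E\in\Th .
\]
Fix $h>0$ and $\gamma\in(0,1)$. A set of nodes is \emph{firm} if it contains the vertices of a $(d-1)$-simplex of measure at least $\gamma h^{d-1}$. Two distinct elements are \emph{neighbours} if their intersection is firm. We assume:
\begin{itemize}
\item $\mathbf{(A1)}$ each element is firm, has diameter at most $h$ and has at most $1/\gamma$ nodes; each node lies in at most $1/\gamma$ elements;
\item $\mathbf{(A2)}$ the graph of neighbours is connected, and so is its restriction to the elements containing any given node;
\item $\mathbf{(A3)}$ the stiffness matrix is $K=\sum_EK_E$, with $\gamma\kappa_E|u|_E^2\le K_E(u)\le\kappa_E|u|_E^2$; the given numbers $\kappa_E>0$ satisfy $\gamma\kappa_E\le\kappa_{E'}$ whenever $E$ and $E'$ share a node;
\item $\mathbf{(A4)}$ $\ND$ is covered by a given family of elements, called clamped, for each of which $E\cap\ND$ is firm.
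\end{itemize}
Condition $\mathbf{(A2)}$ is the stiff connectivity of \cite{DS,KPSZ}. Given $\bbf$ in the range of $K$, the problem is to approximate a solution of
\begin{equation}\label{eq:pb}
Ku^*=\bbf
\end{equation}
in the seminorm $\|\cdot\|_K$.

\paragraphNew{Networks of rigid bodies.}
A \emph{network} is a multigraph without loops, with $m$ edges, on a vertex set $V\cup\{0\}$. Every vertex is joined by a path to the \emph{ground} $0$, so that $|V|\le m$. Each $v\in V$ has a position $x_v\in\R^d$. Each edge $e$ has a weight $c_e>0$ and a position $x_e$, with $|x_e-x_v|\le h$ for its endpoints $v\in V$. The energy of $r=(r_v)\in RM^V$ is
\begin{equation}\label{eq:net}
A(r):=\sum_{e=\{u,v\}}c_e\,\|r_u-r_v\|^2_{x_e,h},\qquad r_0:=0 .
\end{equation}
This form is positive definite. No bound is imposed on the weights or on the degrees. We take $m$ to be at most a constant times the input size $N$.

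\section{The multilevel method}\label{s:method}

In this section we construct an approximate inverse of the matrix $A$ in \eqref{eq:net}. After a dilation, $h=1$. Let $J$ be the least positive integer such that $2^J>4dm(J+1)$, so that $J\lesssim\log N$. We set
\begin{equation}\label{eq:param}
\eta:=\frac1{9J},\qquad\theta:=\exp(\eta),\qquad\Lambda:=\frac{\sqrt d}{\eta}.
\end{equation}

\subsection{The local spaces}

\paragraphNew{Cells.}
Given a shift $\sigma\in\{0,\dots,2^J-1\}^d$, the \emph{cells} of level $j\in\{0,\dots,J\}$ are the cubes $\sigma+2^j(z+[0,1)^d)$, $z\in\mathbb Z^d$. An edge $e$ belongs to the cell that contains $x_e$. A cell $Q$ of level $j$, with centre $x_Q$, carries the following form on $RM$:
\[
W_Q(r):=\|r\|^2_{x_Q,\,2^j\Lambda}.
\]

\begin{lem}\label{lm:W}
If $Q$ has level $j$ and lies in the cell $P$ of level $j+1$, then
\begin{equation}\label{eq:W}
\theta^{-1}W_Q\preceq W_P\preceq4\theta\,W_Q .
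\end{equation}
If $Q$ has level $0$ and $x\in Q$, then $\theta^{-1}\|r\|_{x,1}^2\le W_Q(r)\le\theta\Lambda^2\|r\|_{x,1}^2$.
\end{lem}

\begin{proof}
Since $|r(y)-r(x)|\le|x-y||\nabla r|$, for $t\ge1$ we have
\begin{equation}\label{eq:move}
\|r\|_{y,\lambda}\le\Big(1+\frac{|x-y|}{\lambda}\Big)\|r\|_{x,\lambda},
\qquad
\|r\|_{x,\lambda}\le\|r\|_{x,t\lambda}\le t\|r\|_{x,\lambda}.
\end{equation}
For $\lambda=2^j\Lambda$ it holds $|x_P-x_Q|/\lambda=\eta/2$, and $(1+\eta/2)^2\le\theta$. Thus \eqref{eq:move} with $t=2$ gives \eqref{eq:W}. For the last claim use $|x-x_Q|/\Lambda\le\eta/2$ and $t=\Lambda$.
\end{proof}

\paragraphNew{Interface spaces.}
Let $V_0:=V$. For $j\ge1$, let $V_j$ be the set of those $v\in V$ whose incident edges do not all belong to one cell of level $j$. Then $V_{j+1}\subseteq V_j$. The space of level $j$ is
\[
X_j:=RM^{V_j}.
\]
For a cell $Q$ of level $j$, let $V(Q)$ be the set of vertices of $V_j$ incident to an edge of $Q$. A vertex lies in at most $3^d$ of these sets on each level. Only cells with $V(Q)\neq\emptyset$ are stored.

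\begin{prop}\label{pr:shift}
With high probability, $\Ot(m)$ operations produce a shift such that
\begin{equation}\label{eq:count}
\sum_{j=0}^J2^j|V_j|\le4dm(J+1).
\end{equation}
For such a shift, $V_J=\emptyset$.
\end{prop}

\begin{proof}
Draw $\sigma$ uniformly. If $v\in V_j$ and $j\ge1$, then for some coordinate $i$ the interval $(x_v^i-1,x_v^i+1]$ contains an integer congruent to $\sigma_i$ modulo $2^j$. The interval contains two integers, so this event has probability at most $2d\,2^{-j}$. The left-hand side of \eqref{eq:count} therefore has mean at most $2dm(J+1)$, and \eqref{eq:count} holds with probability at least $1/2$. It can be checked in $\Ot(m)$ operations, and we repeat the draw until it holds. The last claim follows from the choice of $J$.
\end{proof}

From now on such a shift is fixed.

\subsection{The local forms}

We use two known results on scalar Laplacians. In both, $s$ is the number of edges, the failure probability is at most $\delta$, and the bounds do not depend on the weights.
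\begin{itemize}
\item $\mathbf{(L1)}$ (\cite{KS}; see also \cite{ST}.) Let $M$ be a nonsingular principal submatrix of a Laplacian. One can construct a symmetric linear operator $Z_0$ with $\frac14M^{-1}\preceq Z_0\preceq M^{-1}$. Its construction and each application cost $s\operatorname{poly}(\log(s/\delta))$. (One merges the deleted vertices, and factorizes the resulting Laplacian approximately.)
\item $\mathbf{(L2)}$ (\cite{DKPRS}, combined with \cite{SS}.) Let $S$ be the Schur complement of the Laplacian of a connected graph onto a set $T$ of vertices, and let $0<\eta<1/2$. In $s\operatorname{poly}(1/\eta,\log(s/\delta))$ operations one can compute a Laplacian $\widetilde S$ on $T$, with $|T|\operatorname{poly}(1/\eta,\log(s/\delta))$ edges, such that $\exp(-\eta)S\preceq\widetilde S\preceq\exp(\eta)S$.
\end{itemize}
We call them $\Ot(m)$ times in total, with $\delta$ a small negative power of $N$. Hence all calls succeed with high probability, and we argue on this event.

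\paragraphNew{The scalar local problem.}
Let $L$ be a Laplacian with $s=\Ot(N)$ edges on a disjoint union $I\cup T$, with $L_{II}$ nonsingular. For $y\in\R^T$, let $H^*y$ be the extension of $y$ of least energy. Then $(LH^*y)_I=0$, and the Schur complement is $S(y)=L(H^*y)$.

\begin{lem}\label{lm:local}
In $\Ot(s+|T|)$ operations one can construct:
\begin{itemize}
\item[(i)] a Laplacian $\widetilde S$ on $T$, with $\Ot(|T|)$ edges, such that $\theta^{-1}S\preceq\widetilde S\preceq\theta S$;
\item[(ii)] a symmetric operator $Z$ such that $\theta^{-1}L_{II}^{-1}\preceq Z\preceq L_{II}^{-1}$;
\item[(iii)] a linear map $H:\R^T\to\R^{I\cup T}$ such that $(Hy)_T=y$ and $\|Hy-H^*y\|_L\le\eta\|y\|_S$.
\end{itemize}
Each of $Z$, $H$, $H^T$ can be applied in $\Ot(s+|T|)$ operations.
\end{lem}

\begin{proof}
We may assume $s\ge1$. Every connected component meets $T$, because $L_{II}$ is nonsingular. Applying $\mathbf{(L2)}$ to each component gives (i).

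Take $Z_0$ from $\mathbf{(L1)}$ with $M=L_{II}$, and put $Z:=\sum_{i<t}(\mathrm{Id}-Z_0M)^iZ_0$. This operator is symmetric, and $\mathrm{Id}-ZM=(\mathrm{Id}-Z_0M)^t$ has spectrum in $[0,(3/4)^t]$. We choose $t\lesssim\log N$ so that
\begin{equation}\label{eq:Z}
\Big(1-\frac{\eta}{2s}\Big)M^{-1}\preceq Z\preceq M^{-1}.
\end{equation}
This gives (ii).

For (iii), contract $T$ to one vertex and compute a spanning tree of maximum weight. In the original graph it is a forest, each tree of which contains exactly one vertex of $T$. Let $\pi(v)\in T$ be that vertex for the tree of $v$, and set $H_0y:=y\circ\pi$. Consider an edge $e=\{u,v\}$ with $\pi(u)\ne\pi(v)$. By maximality, every edge on the forest paths from $u$ to $\pi(u)$ and from $v$ to $\pi(v)$ has weight at least $c_e$. So $\pi(u)$ and $\pi(v)$ are joined by a simple path of at most $s$ edges of weight at least $c_e$. The Cauchy--Schwarz inequality for $H^*y$ along this path yields
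\[
c_e\big(y_{\pi(u)}-y_{\pi(v)}\big)^2\le s\,L(H^*y)=s\,S(y).
\]
The other edges do not contribute to $L(H_0y)$, hence $\|H_0y\|_L\le s\|y\|_S$.

The vector $z:=H_0y-H^*y$ is supported in $I$ and is $L$-orthogonal to $H^*y$. Therefore $\|z\|_M\le s\|y\|_S$, and $(LH_0y)_I=Mz$. We define
\[
Hy:=H_0y-Z(LH_0y)_I ,
\]
where the last term is extended by zero to $T$. Then $Hy-H^*y=(\mathrm{Id}-ZM)z$, and (iii) follows from \eqref{eq:Z}. The cost bounds are read from these formulas.
\end{proof}

\paragraphNew{The cell forms.}
If $L$ is a Laplacian with weights $w_e$ on a subset of $V\cup\{0\}$, and $W$ is a form on $RM$, we write
\[
(L\otimes W)(r):=\sum_{e=\{u,v\}}w_e\,W(r_u-r_v),\qquad r_0=0 .
\]
In a $W$-orthonormal basis of $RM$ this is a sum of copies of $L$. Hence scalar inequalities and scalar extensions apply to it componentwise.

We assign to each cell $Q$ a Laplacian $L_Q$ on $V(Q)\cup\{0\}$, by induction on the level. On level $0$, it consists of the edges of the network that belong to $Q$, with their weights. Let now $P$ be a cell of level $j+1$, and let $Q$ range over its children. We set
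\[
L_P^+:=\sum_{Q\subset P}L_Q,\qquad I_P:=\bigcup_{Q\subset P}V(Q)\setminus V_{j+1},\qquad T_P:=V(P)\cup\{0\}.
\]
Then $L_P^+$ is a Laplacian on $I_P\cup T_P$. Let $S_P$ be its Schur complement onto $T_P$. Lemma~\ref{lm:local} provides $L_P:=\widetilde S_P$ and the operators $Z_P$, $H_P$. As for a virtual element, the exact form $S_P$ is never computed.

The corresponding global forms are
\[
A_j:=\sum_{Q}L_Q\otimes W_Q,\qquad
A_j^+:=\sum_{P}L_P^+\otimes W_P,\qquad
S_j:=\sum_PS_P\otimes W_P ,
\]
where $Q$ has level $j$ and $P$ has level $j+1$. The first two act on $X_j$, the third on $X_{j+1}$.

\begin{prop}\label{pr:forms}
The construction is well defined, and all these forms are positive definite. The Schur complement of $A_j^+$ onto $X_{j+1}$ is $S_j$. Moreover,
\begin{gather}
\theta^{-1}A\preceq A_0\preceq\theta\Lambda^2A,\label{eq:A0}\\
\theta^{-1}A_j\preceq A_j^+\preceq4\theta A_j,\qquad
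\theta^{-1}S_j\preceq A_{j+1}\preceq\theta S_j .\label{eq:Aj}
\end{gather}
\end{prop}

\begin{proof}
Lemma~\ref{lm:W} gives \eqref{eq:A0}, so $A_0$ is positive definite. Suppose that $A_j$ is. The form $A_j^+$ is obtained from $A_j$ by replacing each $W_Q$ with the form $W_P$ of its parent. Thus \eqref{eq:W} gives the first part of \eqref{eq:Aj}, and $A_j^+$ is positive definite.

All the network edges at a vertex of $V_j\setminus V_{j+1}$ belong to one cell of level $j+1$. Hence the sets $I_P$ partition $V_j\setminus V_{j+1}$, and a vertex of $I_P$ occurs in no $L^+_{P'}$ with $P'\neq P$. The block of $A_j^+$ on these vertices is then the direct sum of the matrices $(L_P^+)_{I_PI_P}\otimes W_P$. They are nonsingular, so Lemma~\ref{lm:local} applies. The minimization over these vertices splits cell by cell and componentwise, and its value is $S_j$. In particular $S_j$ is positive definite. Lemma~\ref{lm:local}(i) gives the second part of \eqref{eq:Aj} and closes the induction.
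\end{proof}

\subsection{The global scheme}

Let $Z_j$ act as $Z_P\otimes W_P^{-1}$ on each $I_P$, and as zero on $V_{j+1}$. Let $H_j:X_{j+1}\to X_j$ keep the values on $V_{j+1}$ and fill each $I_P$ by applying $H_P$ componentwise, with value zero at the ground.

Since $X_J=\{0\}$, we start from $B_J:=0$ and $\alpha_J:=1$. For $j=J-1,\dots,0$ we define
\begin{align}
\beta_j&:=\tfrac14\theta^{-9}\alpha_{j+1},&
C_j&:=\theta^{-4}\big(Z_j+H_jB_{j+1}H_j^T\big),\label{eq:C}\\
\alpha_j&:=\frac{4\beta_j}{(1+\beta_j)^2},&
B_j&:=\frac4{(1+\beta_j)^2}\Big((1+\beta_j)C_j-C_jA_jC_j\Big).\label{eq:B}
\end{align}
All these operators are symmetric, and $0<\alpha_j\le1$. They are applied recursively and never assembled. The preconditioner for $A$ is $B_0$.

\section{Stability and convergence analysis}\label{s:theory}

\subsection{The two-level estimate}

\begin{prop}\label{pr:two}
If $\alpha_{j+1}A_{j+1}^{-1}\preceq B_{j+1}\preceq A_{j+1}^{-1}$, then $\beta_jA_j^{-1}\preceq C_j\preceq A_j^{-1}$.
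\end{prop}

\begin{proof}
Every $x\in X_j$ is uniquely written as $x=z+H_jy$, where $y\in X_{j+1}$ and $z$ vanishes on $V_{j+1}$. Let $H_j^*$ be the extension of least $A_j^+$-energy, and let $w:=H_jy-H_j^*y$. Then $w$ vanishes on $V_{j+1}$, and Lemma~\ref{lm:local}(iii), summed over cells and components, gives $\|w\|_{A_j^+}\le\eta\|y\|_{S_j}$. By orthogonality,
\[
A_j^+(x)=A_j^+(z+w)+S_j(y).
\]
We compare this with $G(x):=A_j^+(z)+S_j(y)$. The triangle inequality yields
\[
(1-\eta)\|x\|_G\le\|x\|_{A_j^+}\le(1+\eta)\|x\|_G .
\]
Since $\eta\le1/9$, we get $\theta^{-3}G\preceq A_j^+\preceq\theta^2G$. With the first part of \eqref{eq:Aj}, it follows that
\begin{equation}\label{eq:G}
\tfrac14\theta^{-4}A_j^{-1}\preceq G^{-1}\preceq\theta^3A_j^{-1}.
\end{equation}
The form $G$ is block diagonal in the variables $(z,y)$. Therefore
\[
G^{-1}=Z_j^*+H_jS_j^{-1}H_j^T ,
\]
where $Z_j^*$ is the inverse of the block of $A_j^+$ on $V_j\setminus V_{j+1}$, extended by zero. Lemma~\ref{lm:local}(ii) gives $\theta^{-1}Z_j^*\preceq Z_j\preceq Z_j^*$. The hypothesis and the second part of \eqref{eq:Aj} give $\alpha_{j+1}\theta^{-1}S_j^{-1}\preceq B_{j+1}\preceq\theta S_j^{-1}$. As $\alpha_{j+1}\le1$, we obtain
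\[
\alpha_{j+1}\theta^{-1}G^{-1}\preceq Z_j+H_jB_{j+1}H_j^T\preceq\theta\,G^{-1}.
\]
The claim follows from \eqref{eq:G} and \eqref{eq:C}.
\end{proof}

\subsection{The condition number and the cost}

\begin{thm}\label{th:net}
For every network, with high probability, the operator $B_0$ is constructed in $\Ot(m)$ operations, can be applied in $\Ot(m)$ operations, and satisfies
\[
(\log N)^{-3}A^{-1}(g)\lesssim B_0(g)\lesssim A^{-1}(g)\qquad\text{for all }g.
\]
The constants do not depend on the weights.
\end{thm}

\begin{proof}
We show by downward induction that $\alpha_jA_j^{-1}\preceq B_j\preceq A_j^{-1}$. For $j=J$ there is nothing to prove. If the claim holds for $j+1$, the spectrum of $C_jA_j$ lies in $[\beta_j,1]$, by Proposition~\ref{pr:two}. From \eqref{eq:B},
\[
B_jA_j=q(C_jA_j),\qquad q(t):=\frac{4t(1+\beta_j-t)}{(1+\beta_j)^2}.
\]
The polynomial $q$ is concave, has maximum $1$, and equals $\alpha_j$ at $t=\beta_j$ and at $t=1$. This proves the claim for $j$. Furthermore,
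\begin{equation}\label{eq:rec}
\frac1{\alpha_j}=\frac1{4\beta_j}+\frac12+\frac{\beta_j}4\le\frac{\theta^9}{\alpha_{j+1}}+1 .
\end{equation}
Since $\theta^{9J}<3$, we infer $1/\alpha_0\le3(J+1)$. The spectral estimate now follows from \eqref{eq:A0}, because $\Lambda\lesssim J\lesssim\log N$.

Let $n_0:=m$ and $n_j:=|V_j|$ for $j\ge1$. The Laplacians $L_Q$ of level $j$ have $\Ot(n_j)$ edges in total. For $j\ge1$ this follows from Lemma~\ref{lm:local}(i) and $\sum_Q|V(Q)|\le3^d|V_j|$. The logarithmic factors do not accumulate, since that bound involves only the number of interface vertices. Consequently the data of level $j+1$ are built in $\Ot(n_j)$ operations, and $A_j$, $Z_j$, $H_j$, $H_j^T$ are applied in $\Ot(n_j)$ operations.

One application of $B_j$ requires two applications of $C_j$, hence two of $B_{j+1}$. The recursion stops at the first empty level. By \eqref{eq:count}, the cost of $B_0$ is at most
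\[
\sum_{j=0}^{J-1}2^j\,\Ot(n_j)=\Ot(m).\qedhere
\]
\end{proof}

\begin{remark}
The constant $4$ in \eqref{eq:W} is critical. With a larger constant, the argument above would bound $1/\alpha_0$ only by a power of $m$. With three recursive calls, the same would happen to the cost. This is why the length $2^j\Lambda$ exceeds the cell size by a logarithmic factor. That choice is paid for only once, in \eqref{eq:A0}.
\end{remark}

\subsection{Reduction to a network and error estimate}

We return to Problem \eqref{eq:pb}, with a general $h$.

\begin{lem}\label{lm:firm}
If $F$ is a firm subset of an element $E$, and $x$ is a node of $E$, then $\sum_{i\in F}|r(p_i)|^2\simeq\|r\|_{x,h}^2$ for all $r\in RM$.
\end{lem}

\begin{proof}
The upper bound follows from \eqref{eq:move}. Let $q_0,\dots,q_{d-1}\in F$ be the vertices of a simplex of measure at least $\gamma h^{d-1}$, and let $\Omega=\nabla r$. The vectors $(q_i-q_0)/h$ form a uniformly conditioned basis of a hyperplane, and $\Omega(q_i-q_0)=r(q_i)-r(q_0)$. This bounds $h|\Omega t|$ for all unit vectors $t$ in the hyperplane. For its unit normal $n$ we have $n\cdot\Omega n=0$ and $t\cdot\Omega n=-n\cdot\Omega t$. So $h|\Omega|$ is bounded as well, and then so is $r(x)=r(q_0)+\Omega(x-q_0)$.
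\end{proof}

We form a network with $V=\Th$, where the position $x_E$ is any node of $E$. Two neighbours $E,E'$ are joined by an edge of weight $\kappa_E+\kappa_{E'}$, placed at a common node. Each clamped element $E$ is joined to the ground by an edge of weight $\kappa_E$, placed at $x_E$. If $\ND=\emptyset$, we join one arbitrary element $E_0$ to the ground in this way. By $\mathbf{(A1)}$ and $\mathbf{(A2)}$, this is a network with $m\lesssim N$.

For each node $i$ we choose an element $E(i)$ containing it. We define
\[
(Rr)_i:=\begin{cases}r_{E(i)}(p_i)&i\notin\ND,\\0&i\in\ND,\end{cases}
\qquad\qquad
D(v):=\sum_{i\notin\ND}\kappa_{E(i)}|v_i|^2 .
\]

\begin{prop}\label{pr:aux}
Under assumptions $\mathbf{(A1)}$--$\mathbf{(A4)}$, the following holds.
\begin{itemize}
\item[(i)] $K(v+Rr)\lesssim D(v)+A(r)$ for every displacement $v$ and every $r\in RM^V$.
\item[(ii)] Every displacement $u$, after subtraction of a rigid motion if $\ND=\emptyset$, can be written as $u=v+Rr$ with $D(v)+A(r)\lesssim K(u)$.
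\end{itemize}
\end{prop}

\begin{proof}
Let $i\in E$. If $i\notin\ND$, by $\mathbf{(A2)}$ we can go from $E$ to $E(i)$ through at most $1/\gamma$ neighbouring elements containing $i$. If $i\in\ND$, we go in the same way to a clamped element containing $i$, and then to the ground. In both cases $(Rr)_i-r_E(p_i)$ is the sum of the jumps of $r$ along the path, evaluated at $p_i$. Each of these values is at most twice the norm $\|\cdot\|_{x_e,h}$ of the jump, by \eqref{eq:move}. The weights along the path are comparable with $\kappa_E$, and each edge serves a bounded number of pairs $(E,i)$. Hence
\begin{equation}\label{eq:chain}
\sum_E\kappa_E\sum_{i\in E}|(Rr)_i-r_E(p_i)|^2\lesssim A(r).
\end{equation}
By $\mathbf{(A3)}$ this gives $K(Rr)\lesssim A(r)$, and also $K(v)\lesssim D(v)$. So (i) holds.

For (ii), let $r_E$ be the minimizer in the definition of $|u|_E$. If $\ND=\emptyset$, we subtract $r_{E_0}$ from $u$ and from all the $r_E$, so that the ground edge has no energy. For two neighbours, Lemma~\ref{lm:firm} yields
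\[
\|r_E-r_{E'}\|_{x_e,h}^2\lesssim\sum_{i\in E\cap E'}|r_E(p_i)-r_{E'}(p_i)|^2\le2|u|_E^2+2|u|_{E'}^2 .
\]
For a clamped element, the same lemma with $F=E\cap\ND$ yields $\|r_E\|_{x_E,h}^2\lesssim|u|_E^2$. Thus $A(r)\lesssim K(u)$. Finally, $v:=u-Rr$ satisfies $|v_i|\le|u|_{E(i)}$, and so $D(v)\lesssim K(u)$.
\end{proof}

We can now prove the main result.

\begin{thm}\label{th:main}
Suppose that $\mathbf{(A1)}$--$\mathbf{(A4)}$ hold. There is a randomized algorithm which, given $\bbf$ in the range of $K$ and $0<\epsilon<1/2$, with high probability returns a displacement $u$ such that
\[
\|u-u^*\|_K\le\epsilon\,\|u^*\|_K
\]
after at most $C\,N\log^cN\,\log(1/\epsilon)$ operations. Here $c$ is an absolute constant, and $C$ depends only on $d$, $\gamma$ and the exponent in the failure probability.
\end{thm}

\begin{proof}
For every $g$ in the range of $K$ we have
\begin{align*}
K^\dagger(g)&=\sup_u\big(2g\cdot u-K(u)\big),\\
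(D^{-1}+RA^{-1}R^T)(g)&=\sup_{v,r}\big(2g\cdot(v+Rr)-D(v)-A(r)\big).
\end{align*}
If $\ND=\emptyset$, then $g$ is orthogonal to the rigid motions. Hence Proposition~\ref{pr:aux} shows that the two quantities are equivalent. By Theorem~\ref{th:net}, the positive definite operator
\[
B:=D^{-1}+RB_0R^T
\]
satisfies $(\log N)^{-3}K^\dagger(g)\lesssim B(g)\lesssim K^\dagger(g)$ on the range of $K$. The nonzero eigenvalues of $BK$ therefore have ratio $\lesssim\log^3N$. The conjugate gradient method with preconditioner $B$, started from zero, reaches the required accuracy in $\lesssim\log^{3/2}N\,\log(1/\epsilon)$ steps \cite{Greenbaum}. The setup and each step cost $\Ot(N)$.
\end{proof}

\section{Applications}\label{s:appl}

In this section the constants may also depend on the shape regularity of the meshes and on the polynomial degree. They never depend on the domain.

\paragraph{Example 1 (trusses and Lagrange elements).}
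Consider a conforming, stiffly connected mesh of shape-regular simplices of diameter $\simeq h$, whose edges are bars. The energy of the truss is
\[
K(u)=\sum_{\{i,l\}}k_{il}\Big((u_i-u_l)\cdot\frac{p_i-p_l}{|p_i-p_l|}\Big)^2 .
\]
Assume that bars sharing a node have comparable stiffnesses $k_{il}$. We divide each $k_{il}$ equally among the simplices containing the bar. The resulting form $K_E$ vanishes exactly on the rigid motions. Up to scaling and translation, the admissible simplices form a compact family, so $\mathbf{(A3)}$ holds. Shape regularity gives $\mathbf{(A1)}$.

Theorem~\ref{th:main} thus covers the trusses of \cite{DS} and \cite{KPSZ}, with no convexity assumption. The same compactness argument applies to Lagrange elements of fixed degree whose nodes satisfy $\mathbf{(A2)}$ and $\mathbf{(A4)}$. Here the elasticity tensor on $E$ must be equivalent to $\mu_E$ times the identity, with $\mu_E\simeq\mu_{E'}$ for touching elements, and $\kappa_E\simeq\mu_Eh^{d-2}$.

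\paragraph{Example 2 (local refinement).}
Let $\Th$ and $\mu_E$ be as in Example 1, and let the body be clamped on a union $\Gamma_D$ of boundary faces. Let $\mathcal T'$ be a shape-regular conforming refinement of $\Th$ with $N$ vertices and \emph{arbitrary grading}. We claim that the conclusion of Theorem~\ref{th:main} holds for the piecewise linear stiffness matrix $K'$ of $\mathcal T'$.

Use the network of $\Th$, calling an element clamped if it has a face in $\Gamma_D$. Regard $Rr$ as a piecewise linear function on $\Th$, hence on $\mathcal T'$. Replace $D$ with
\[
D'(v):=\sum_{E\in\Th}\mu_E\big(\|\nabla v\|_{L^2(E)}^2+h^{-2}\|v\|_{L^2(E)}^2\big).
\]
Part (i) of Proposition~\ref{pr:aux} persists, since $K'(v)\lesssim D'(v)$ and $K'(Rr)\lesssim A(r)$.

For part (ii), let $\varepsilon(u)$ be the symmetric gradient. The Korn and trace inequalities on $E$ provide $r_E\in RM$ such that
\[
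\|\nabla(u-r_E)\|_{L^2(E)}^2+h^{-2}\|u-r_E\|_{L^2(E)}^2+h^{-1}\|u-r_E\|_{L^2(\partial E)}^2\lesssim\|\varepsilon(u)\|_{L^2(E)}^2 .
\]
On a face $F$ of $\Th$, Lemma~\ref{lm:firm} gives $\|r\|^2_{L^2(F)}\simeq h^{d-1}\|r\|^2_{x_e,h}$. Therefore $A(r)\lesssim K'(u)$, after subtraction of $r_{E_0}$ if $\Gamma_D=\emptyset$. Writing $u-Rr=(u-r_E)+(r_E-Rr)$ on $E$ and using \eqref{eq:chain}, we obtain $D'(u-Rr)\lesssim K'(u)$.

Finally, let $h_T$ be the diameter of $T\in\mathcal T'$, and let $\mu_T$ be the modulus of the element of $\Th$ containing it. Then
\[
D'(v)\simeq\sum_{T\in\mathcal T'}\mu_T\Big(h_T^{d-2}\sum_{i,l\in T}|v_i-v_l|^2+h^{-2}h_T^d\sum_{i\in T}|v_i|^2\Big).
\]
For each component of $v$, the right-hand side is a nonsingular principal submatrix of a Laplacian with $O(N)$ edges. We replace $D^{-1}$ with the operator given by $\mathbf{(L1)}$ and conclude as in Theorem~\ref{th:main}.

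\paragraph{Example 3 (mixed method with arbitrary contrast).}
Consider the scheme of \cite{DLV} on a polyhedral mesh in $\R^3$ with $N$ elements of diameter at most $h$. Each element is star-shaped with respect to a ball of radius $\gamma h$, and each face with respect to a disk of radius $\gamma h$. Let the compliance tensor on $E$ be equivalent to $k_E$ times the identity, and let the stabilization parameter be $\simeq k_E$. The numbers $k_E>0$ are \emph{arbitrary}.

The displacement space is $RM^{\Th}$. A discrete stress $\tau$ is determined by its tractions $\tau\bbn$. On each face $F$ these range over the restrictions of $RM$ to $F$, and $\div\tau\in RM$ on each element. With $\Pi_E\tau$ the mean of $\tau$ on $E$, the local form satisfies
\[
a_E^h(\tau,\tau)\simeq k_E\big(h^3|\Pi_E\tau|^2+h\|(\tau-\Pi_E\tau)\bbn\|_{L^2(\partial E)}^2\big).
\]
Integration by parts against $\div\tau$ gives $\|\div\tau\|_{L^2(E)}\lesssim h^{-1/2}\|\tau\bbn\|_{L^2(\partial E)}$. Integration by parts against $(\Pi_E\tau)(x-x_E)$, with $x_E$ the barycentre, then gives $h^3|\Pi_E\tau|^2\lesssim h\|\tau\bbn\|^2_{L^2(\partial E)}$. By the triangle inequality, $a_E^h(\tau,\tau)\simeq k_Eh\|\tau\bbn\|_{L^2(\partial E)}^2$. The global stress matrix $M$ is thus equivalent to the block diagonal matrix
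\[
M_0(\tau):=\sum_Fk_Fh\,\|\tau\bbn\|_{L^2(F)}^2 ,
\]
where $k_F$ is the sum of $k_E$ over the elements adjacent to $F$.

Let $Y$ be the matrix of $(\div\tau,r)=\sum_F\int_F\tau\bbn\cdot[r]$, where $[r]$ is the jump, or the trace on the boundary. Each jump is an admissible traction. Arguing as in Lemma~\ref{lm:firm}, with $x_F$ the barycentre of $F$, we get
\[
(YM^{-1}Y^T)(r)\simeq\sum_F\frac{\|[r]\|_{L^2(F)}^2}{k_Fh}\simeq\sum_F\frac h{k_F}\,\|[r]\|_{x_F,h}^2 .
\]
This is the energy $A$ of a network with one edge for each face.

Preconditioned by $\operatorname{diag}(M,YM^{-1}Y^T)^{-1}$, the saddle point matrix of the scheme has eigenvalues in $\{1,(1\pm\sqrt5)/2\}$ \cite{MGW}. By Theorem~\ref{th:net}, with $\operatorname{diag}(M_0^{-1},B_0)$ the moduli of the eigenvalues have ratio $\lesssim\log^3N$. The minimal residual method \cite{Greenbaum} therefore reaches relative accuracy $\epsilon$ in the norm $(M(\tau)+A(r))^{1/2}$ with $\Ot(N\log(1/\epsilon))$ operations, with high probability and uniformly in the $k_E$.

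\section{Conclusions}

We have shown that well-shaped, stiffly connected trusses and elasticity discretizations can be solved in nearly linear time on arbitrary domains. The proof combines rigid motions as element unknowns, virtual condensation on dyadic cells, and a critically balanced multilevel cycle.

The result is a complexity bound in exact arithmetic. We have not optimized the power of the logarithm or tested the method numerically. The constants depend on the anisotropy of the elasticity tensor, and in particular they degenerate in the incompressible limit. That limit remains to be studied, as do graded meshes that do not refine a quasi-uniform one.

\end{document}
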